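\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Xf}{X_{\mathrm{free}}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Additive bounds on the norm of random matrices]
{Sharp additive bounds on the norm of Gaussian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symmetric matrix with independent entries
$X_{ij}\sim N(0,b_{ij}^2)$. We prove that
\[
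\bigg|\,\EE\|X\|-\inf_{z>0}\max_i\Big\{\frac1{z_i}+\sum_jb_{ij}^2z_j\Big\}\bigg|
\lesssim\EE\max_{ij}|X_{ij}|
\]
in every dimension and for every variance pattern. The order of the error
cannot be improved. This strengthens the bounds of Bandeira and van Handel
and of Lata{\l}a, van Handel and Youssef. For $n\times n$ Gaussian matrices
with arbitrary mean and covariance, the same method gives
$\EE\|X\|\le\|\Xf\|+7v(X)\sqrt{\log n}$, which answers a question of
Bandeira, Boedihardjo and van Handel. The upper bounds rest on the fact that
a regularization of Lehner's variational formula is a supermartingale along
matrix Brownian motion. We also treat rectangular matrices, symmetrically
distributed non-Gaussian entries, and sparse matrices.
\end{abstract}

\maketitle

\section{Introduction}

How accurately can the spectral norm of a random matrix be read off from the
variances of its entries? Let $X$ be the $n\times n$ symmetric matrix with
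$X_{ij}=b_{ij}g_{ij}$, where $\{g_{ij}:i\ge j\}$ are independent $N(0,1)$
variables and $b_{ij}=b_{ji}$ are real numbers. Set
\[
\sigma:=\max_i\Big(\sum_jb_{ij}^2\Big)^{1/2},\qquad
\sigma_*:=\max_{ij}|b_{ij}|.
\]
Bandeira and van Handel \cite[Theorem 1.1]{BvH16} proved that
\begin{equation}\label{eq:bvh}
\EE\|X\|\le(1+\varepsilon)\Big\{2\sigma+
\frac{6}{\sqrt{\log(1+\varepsilon)}}\,\sigma_*\sqrt{\log n}\Big\},
\qquad 0<\varepsilon\le\tfrac12.
\end{equation}
For inhomogeneous variances either term can be too large, and later work has
dealt with the two terms separately.

The second term should not depend on the dimension. Let
$b_1^*\ge\dots\ge b_n^*$ be the row maxima $\max_j|b_{ij}|$ in decreasing
order, and put
\[
\Gamma:=\max_i b_i^*\sqrt{\log(i+1)}.
\]
At least $i/2$ independent entries have standard deviation $b_i^*$ or more,
so $\Gamma\lesssim\EE\max_{ij}|X_{ij}|$. Lata{\l}a, van Handel and Youssef
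\cite{LvHY18} settled a conjecture of Lata{\l}a by showing that
$\EE\|X\|\asymp\sigma+\Gamma$. Their proof cuts the matrix into several
pieces, and so loses the constant $2$ in front of $\sigma$.

The first term has the right constant when the rows have equal variance, but
not in general. Free probability suggests replacing it by
\begin{equation}\label{eq:Lambda}
\Lambda:=\inf_{z\in(0,\infty)^n}\max_i\Big\{\frac1{z_i}+\sum_jb_{ij}^2z_j\Big\},
\end{equation}
which is the norm of the free model of $X$; see \cite{Leh99} and
\cite[Lemma 3.2]{BBvH23}. One has $\sigma\le\Lambda\le2\sigma$. Indeed,
$z_i=1/\sigma$ gives the upper bound, and if the maximum in
\eqref{eq:Lambda} equals $\lambda$, then all $z_j\ge1/\lambda$ and hence
$\lambda\ge\sigma^2/\lambda$. The theory of intrinsic freeness
\cite{BBvH23,BCSvH24} yields
\[
\big|\EE\|X\|-\Lambda\big|\lesssim(\sigma\sigma_*)^{1/2}(\log n)^{3/4},
\]
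and Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW26}
recently improved the upper bound to
\begin{equation}\label{eq:fock}
\EE\|X\|-\Lambda\lesssim\sigma_*\sqrt{\log n}+(\sigma\sigma_*^2\log n)^{1/3}.
\end{equation}
These errors depend on the dimension, and they grow as a power of $\sigma$.

Our main result has the right leading term and the right error at once.

\begin{thm}\label{thm:main}
Let $X$ be the $n\times n$ symmetric matrix with $X_{ij}=b_{ij}g_{ij}$ as
above. Then
\[
\Lambda-10\,\sigma_*\le\EE\|X\|\le\Lambda+13\,\Gamma.
\]
In particular, $\big|\EE\|X\|-\Lambda\big|\lesssim\EE\max_{ij}|X_{ij}|$.
\end{thm}

Two aspects of the theorem deserve comment.
\begin{itemize}
\item The errors are additive and involve neither $n$ nor $\sigma$. Even the
consequence $\EE\|X\|\le2\sigma+13\Gamma$ appears to be new. It contains the
upper bound of \cite{LvHY18} on the spectral norm, with the optimal leading
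constant and a short proof.
\item Both errors are of optimal order. The upper one is attained, up to a
constant, even by matrices with $\sigma\gg\Gamma$ (Section~\ref{sec:stars}).
\end{itemize}
When $\Lambda=2\sigma$ and $\sigma\gg\sigma_*\sqrt{\log n}$, Brailovskaya and
van Handel \cite{BrvH24} have a finer upper bound, with an error at the
Tracy--Widom scale. We do not recover it. As they point out, no bound at that
scale can hold in general with $\Lambda$ as the leading term.

The proof of the upper bound extends to dependent entries. A self-adjoint
matrix with jointly Gaussian entries can be written as
$X=A_0+\sum_{k\ge1}g_kA_k$, with deterministic self-adjoint $A_k$ and
independent $N(0,1)$ variables $g_k$. Let $v(X)^2$ be the norm of the
covariance matrix of the $n^2$ entries of $X$. The free model $\Xf$ is
obtained by replacing the $g_k$ by free semicircular variables. We use it only
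through Lehner's formula (\cite{Leh99}, \cite[Lemma 2.4]{BBvH23}):
\begin{equation}\label{eq:lehner}
\|\Xf\|=\max_{\pm}\,\inf_{Z>0}\lambda_{\max}
\Big({\pm A_0}+Z^{-1}+\sum_{k\ge1}A_kZA_k\Big).
\end{equation}

\begin{thm}\label{thm:general}
Every $n\times n$ self-adjoint matrix $X$ with jointly Gaussian entries
satisfies
\[
\EE\|X\|\le\|\Xf\|+2v(X)\big(1+\sqrt{2\log 2n}\big).
\]
In particular, $\EE\|X\|\le\|\Xf\|+7v(X)\sqrt{\log n}$ for $n\ge2$.
\end{thm}

Bandeira, Boedihardjo and van Handel \cite{BBvH23} asked whether a bound of
this form holds. A partial answer, with an extra term as in \eqref{eq:fock},
is given in \cite{BKNPW26}. (That paper also has a bound with the larger
leading term $2\|\EE X^2\|^{1/2}$ and a parameter smaller than $v(X)$, which
is not comparable to ours.) For independent entries $v(X)\le\sqrt2\,\sigma_*$,
so Theorem~\ref{thm:general} gives
\begin{equation}\label{eq:ten}
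\EE\|X\|\le\Lambda+10\,\sigma_*\sqrt{\log n},\qquad n\ge2.
\end{equation}
This improves both terms of \eqref{eq:bvh} for every $\varepsilon$.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.
Section~\ref{sec:ext} contains the proof of Theorem~\ref{thm:general},
followed by rectangular matrices, non-Gaussian entries and tail bounds.
Section~\ref{sec:ex} treats sparse matrices and the optimality of the errors.

Here is the idea behind the upper bounds. We reveal $X$ gradually along a
Brownian motion. When a part $A$ has been revealed and a fraction $s$ of the
variance remains, Lehner's formula predicts that the top eigenvalue will end
up at $\inf_Z\lambda_{\max}(A+Z^{-1}+s\,\EE[XZX])$. We replace
$\lambda_{\max}$ by $\Tr\exp$ and show that this prediction barely grows on
average. An increment of $A$ can be absorbed by the opposite increment of
$Z^{-1}$, and the resulting It\^o term is paid for by the decrease of $s$.
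What is left is small if the minimizer $Z$ is not too large. To ensure this we
add a term $sVZV$, where $V$ has the size of a single entry. The first order
condition for $Z$ then supplies every estimate we need. Allowing $V$ to vary
from row to row removes the dimension.

Several ingredients have precedents. The trace exponential is the standard
tool of matrix concentration \cite{Tro12}, and interpolation between $X$ and
$\Xf$ is the method of \cite{BBvH23}. Wang, Lau and Zhou \cite{WLZ26} build
potentials from the free model of the randomness not yet revealed, and
Kathuria \cite{Kat26} uses Lehner's formula, with a different regularizer, as
the potential of a discrepancy walk. The way we move $Z$ is akin to the method
of random characteristics \cite{vSW19}. The new points are the regularizer
$sVZV$ and its use in Lemmas~\ref{lem:interp} and~\ref{lem:stat}. The lower
bound is a separate argument. It averages the usual self-consistent equation
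for the resolvent against the optimizer of the problem dual to
\eqref{eq:Lambda}.

\subsection*{Notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ universal, and $a\asymp b$ if
also $b\lesssim a$. Inequalities between self-adjoint matrices refer to the
semidefinite order, and $Z>0$ means that $Z$ is positive definite. The
Euclidean norm of a vector is $|u|$, and $\|\cdot\|_\HS$ is the
Hilbert--Schmidt norm. In the proofs we ignore the trivial case in which $X$
is deterministic.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The upper bound}

For a symmetric matrix $Z$, let $\cD(Z)$ be the diagonal matrix with entries
\[
\cD(Z)_{ii}:=\sum_jb_{ij}^2Z_{jj}.
\]
The upper bound comes from the following inequality.

\begin{prop}\label{prop:main}
Let $V=\diag(v_1,\dots,v_n)$, where $v_i>0$ and $v_i\ge\max_j|b_{ij}|$. For
all real symmetric matrices $A$ and $Z>0$,
\[
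\EE\Tr e^{A+X}\le\Tr\exp\big(A+Z^{-1}+\cD(Z)+I+2V+5V^2\big).
\]
\end{prop}

We first deduce the upper bound from it. Whether $X-\lambda I$ is negative
definite is unaffected by a congruence, so each row may be given its own
temperature.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Let $L_i=\log(i+1)$ and $L=\diag(L_i)$. After scaling and permuting the
indices, we may assume that $\Gamma=1$ and
\begin{equation}\label{eq:norm}
b_{ij}^2\le1/L_j\quad\text{for all }i,j.
\end{equation}
The entries of $L^{1/2}XL^{1/2}$ then have variances $L_iL_jb_{ij}^2\le L_i$.
Fix $\lambda\in\mathbb R$ and $z\in(0,\infty)^n$, and apply
Proposition~\ref{prop:main} to this matrix with $V=L^{1/2}$, $A=-\lambda L$
and $Z=\diag(z_i/L_i)$. As $L_i\ge\log2$ implies $1+2\sqrt{L_i}\le4L_i$, we
obtain
\begin{equation}\label{eq:mgf}
\EE\Tr e^{L^{1/2}(X-\lambda I)L^{1/2}}
\le\sum_i\exp\bigg(L_i\Big\{\frac1{z_i}+\sum_jb_{ij}^2z_j+9-\lambda\Big\}\bigg).
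\end{equation}
If $\lambda_{\max}(X)\ge\lambda$, the exponent on the left has a nonnegative
eigenvalue, so the trace is at least one. Take $\lambda=\Lambda+11+t$ with
$t\ge0$, and let $z$ approach the infimum in \eqref{eq:Lambda}. This gives
\[
\PP[\lambda_{\max}(X)\ge\Lambda+11+t]\le\sum_{i\ge1}(i+1)^{-2-t}
\le\Big(\frac{\pi^2}6-1\Big)2^{-t}.
\]
The same bound holds for $-X$. Integrating in $t$ yields
\[
\EE\|X\|\le\Lambda+11+\frac{2(\pi^2/6-1)}{\log2}\le\Lambda+13.\qedhere
\]
\end{proof}

Proposition~\ref{prop:main} is based on two lemmas, which we state in a form
that will also give Theorem~\ref{thm:general}. Let $\HH$ be the space of
either the real symmetric or the complex Hermitian $n\times n$ matrices. Let
$\cS:\HH\to\HH$ be a linear map that preserves positive semidefiniteness and
satisfies $\Tr[M\cS(N)]=\Tr[\cS(M)N]$. Fix $V>0$ in $\HH$ and define
\[
\cT(Z):=\cS(Z)+VZV.
\]
For $s>0$, we call a pair of positive definite matrices $\rho,Z\in\HH$
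\emph{$s$-stationary} if
\begin{equation}\label{eq:stat}
\rho=sZ\cT(\rho)Z.
\end{equation}

\begin{lem}\label{lem:interp}
Let $W=\sum_kg_kA_k$ with $A_k\in\HH$, and let $K:(0,\infty)\to\HH$ be smooth
with $K(s)\ge0$. Suppose that
\begin{equation}\label{eq:hyp}
\Tr\big[\rho\big(\EE[WZW]-\cT(Z)\big)\big]
+\frac{s^2}2\,\EE\Tr\big[\rho\,\cT(ZWZ)^2\big]\le\Tr[\rho K'(s)]
\end{equation}
for every $0<s\le1$ and every $s$-stationary pair $\rho,Z$. Then for all
$A\in\HH$ and all $Z>0$ in $\HH$,
\[
\EE\Tr e^{A+W}\le\Tr\exp\big(A+Z^{-1}+\cS(Z)+2V+K(1)\big).
\]
\end{lem}

\begin{proof}
For a smooth curve $M(x)$ in $\HH$ with $M(0)=M$, we have
\begin{equation}\label{eq:second}
\frac{d^2}{dx^2}\Big|_{x=0}\Tr e^{M(x)}=\Tr[e^MM''(0)]+Q_M(M'(0)),
\end{equation}
where, in an eigenbasis of $M$ with eigenvalues $\mu_a$,
\[
Q_M(R):=\sum_{a,b}|R_{ab}|^2\int_0^1e^{t\mu_a+(1-t)\mu_b}\,dt.
\]
The integral is at most $(e^{\mu_a}+e^{\mu_b})/2$, so
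$0\le Q_M(R)\le\Tr[e^MR^2]$.

\emph{Step 1: the potential.} For $A\in\HH$ and $s>0$, define
\[
\Phi(A,s):=\inf_{Z>0}\Tr e^{M},\qquad
M=M(A,s,Z):=A+Z^{-1}+s\cT(Z)+K(s).
\]
Since $M\ge A+Z^{-1}+sVZV$, the function $Z\mapsto\Tr e^M$ tends to infinity
when $\|Z\|$ or $\|Z^{-1}\|$ does. By \eqref{eq:second}, its second derivative
in a direction $H\ne0$ is at least $2\Tr[e^MZ^{-1}HZ^{-1}HZ^{-1}]>0$. It
therefore has a unique critical point, which is its minimizer. By the implicit
function theorem the minimizer is a smooth function of $(A,s)$, and hence so
is $\Phi$.

Fix $(A,s)$ with $s\le1$, let $Z$ be the minimizer, and put $\rho=e^M$. The
first order condition is $Z^{-1}\rho Z^{-1}=s\cT(\rho)$, so the pair $\rho,Z$
is $s$-stationary. Since the derivative in $Z$ vanishes,
\begin{equation}\label{eq:ds}
\partial_s\Phi(A,s)=\Tr\big[\rho\big(\cT(Z)+K'(s)\big)\big].
\end{equation}

\emph{Step 2: a differential inequality.} For $H\in\HH$ and small $x$, set
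\[
Z_x:=(Z^{-1}-xH)^{-1}=Z+xZHZ+x^2ZHZHZ+O(x^3).
\]
Using $Z_x$ as a competitor in the infimum gives
\[
\Phi(A+xH,s)\le\Tr\exp\big(A+Z^{-1}+s\cT(Z_x)+K(s)\big),
\]
with equality at $x=0$. The second derivatives at $x=0$ are therefore ordered
in the same way, and \eqref{eq:second} yields
\[
\tfrac12\partial_H^2\Phi(A,s)\le s\Tr[\rho\,\cT(ZHZHZ)]
+\frac{s^2}2\Tr[\rho\,\cT(ZHZ)^2].
\]
By \eqref{eq:stat}, the first term on the right equals
$\Tr[sZ\cT(\rho)Z\,HZH]=\Tr[\rho HZH]$. Summing over $H=A_k$ and using
\eqref{eq:hyp} and \eqref{eq:ds}, we find
\begin{equation}\label{eq:heat}
\frac12\sum_k\partial_{A_k}^2\Phi(A,s)\le\partial_s\Phi(A,s),
\qquad A\in\HH,\ 0<s\le1.
\end{equation}

\emph{Step 3: integration.} Let $W_t=\sum_kB_k(t)A_k$, where the $B_k$ are
independent standard Brownian motions. By It\^o's formula and \eqref{eq:heat},
$\Phi(A+W_t,1-t)$ is a local supermartingale on $[0,1)$. It is nonnegative,
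hence a supermartingale. Since $\Tr\exp$ is monotone and $M(A,s,Z)\ge A$,
\[
\EE\Tr e^{A+W_t}\le\EE\,\Phi(A+W_t,1-t)\le\Phi(A,1),\qquad t<1.
\]
Fatou's lemma gives $\EE\Tr e^{A+W}\le\Phi(A,1)$.

Finally, given any $Z>0$, let $\tilde Z=(Z^{-1}+V)^{-1}$. Then $\tilde Z\le Z$
and $\tilde Z\le V^{-1}$, so
\[
\tilde Z^{-1}+\cT(\tilde Z)\le Z^{-1}+\cS(Z)+2V.
\]
Using $\tilde Z$ as a competitor for $\Phi(A,1)$ completes the proof.
\end{proof}

To verify \eqref{eq:hyp} we need three consequences of stationarity.

\begin{lem}\label{lem:stat}
Every $s$-stationary pair satisfies
\[
\textup{(a)}\ \ sZV\rho VZ\le\rho,\qquad
\textup{(b)}\ \ ZVZ\le s^{-1/2}Z,\qquad
\textup{(c)}\ \ s\Tr[\rho\,\cS(ZV^2Z)]\le\Tr[\rho V^2].
\]
\end{lem}

\begin{proof}
Equation \eqref{eq:stat} expresses $\rho$ as the sum of the positive
semidefinite matrices $sZ\cS(\rho)Z$ and $sZV\rho VZ$, so each is at most
$\rho$. This gives (a), and (c) follows by taking the trace of
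$sZ\cS(\rho)Z\le\rho$ against $V^2$. Let $\mu=\|Z^{1/2}VZ^{1/2}\|$. As $VZ$ is
similar to $Z^{1/2}VZ^{1/2}$, there is $x\ne0$ with $VZx=\mu x$. Testing (a)
on $x$ gives $s\mu^2\le1$, which is equivalent to (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We apply Lemma~\ref{lem:interp} with $W=X$ and $\cS=\cD$. Let $\rho,Z$ be
$s$-stationary, and write $N=ZV^2Z$. By Lemma~\ref{lem:stat}(c),
\begin{equation}\label{eq:budget}
s\Tr[\rho\,\cD(N)]\le\Tr[\rho V^2].
\end{equation}
We bound each term of \eqref{eq:hyp} by means of \eqref{eq:budget}. We will
use that $|b_{ij}|\le\min(v_i,v_j)$, and that every symmetric matrix $Y$ and
vector $u$ satisfy
\begin{equation}\label{eq:cov}
\langle u,\EE[XYX]u\rangle=\langle u,\cD(Y)u\rangle
+\sum_{i\ne j}b_{ij}^2u_iu_jY_{ij}.
\end{equation}

\emph{The drift.} Two applications of the Cauchy--Schwarz inequality give
\begin{align*}
\sum_{i\ne j}b_{ij}^2u_iu_jZ_{ij}
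&\le\sum_j|u_j|\sum_i|b_{ij}u_i|\,|v_iZ_{ij}|
\le\sum_j|u_j|\Big(\sum_ib_{ij}^2u_i^2\Big)^{1/2}N_{jj}^{1/2}\\
&\le|u|\,\langle u,\cD(N)u\rangle^{1/2}
\le\frac{|u|^2+s\langle u,\cD(N)u\rangle}{2\sqrt s}.
\end{align*}
Write $\rho$ as a sum of matrices $uu^*$. As $\cT(Z)\ge\cD(Z)$, equations
\eqref{eq:budget} and \eqref{eq:cov} give
\begin{equation}\label{eq:e1}
\Tr\big[\rho\big(\EE[XZX]-\cT(Z)\big)\big]\le\frac{\Tr[\rho(I+V^2)]}{2\sqrt s}.
\end{equation}

\emph{The fluctuation of $\cD$.} Let $D_i=\diag(b_{i1}^2,\dots,b_{in}^2)$, so
that $\cD(Y)_{ii}=\Tr[D_iY]$ and $D_i\le V^2$. For symmetric $Y$,
\[
\EE(\Tr[XY])^2\le2\sum_{j,k}b_{jk}^2Y_{jk}^2\le2\Tr[VYVY].
\]
Take $Y=ZD_iZ$. Using Lemma~\ref{lem:stat}(b) twice and then $D_i\le V^2$, we
get
\[
\EE\big[\cD(ZXZ)_{ii}^2\big]\le2\Tr[D_i(ZVZ)D_i(ZVZ)]
\le\frac2s\Tr[D_iZD_iZ]\le\frac2s\,\cD(N)_{ii}.
\]
Multiplying by $s^2\rho_{ii}$, summing over $i$ and using \eqref{eq:budget}
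gives
\begin{equation}\label{eq:e2}
s^2\,\EE\Tr[\rho\,\cD(ZXZ)^2]\le2\Tr[\rho V^2].
\end{equation}

\emph{The fluctuation of the regularizer.} As $N\ge0$, we have
$2u_iu_jN_{ij}\le u_i^2N_{jj}+u_j^2N_{ii}$. Thus \eqref{eq:cov} gives
$\EE[XNX]\le2\cD(N)$. By Lemma~\ref{lem:stat}(a) and \eqref{eq:budget},
\begin{equation}\label{eq:e3}
s^2\,\EE\Tr[\rho(VZXZV)^2]=s^2\Tr\big[ZV\rho VZ\,\EE[XNX]\big]
\le2s\Tr[\rho\,\cD(N)]\le2\Tr[\rho V^2].
\end{equation}

Now $\cT(ZXZ)=\cD(ZXZ)+VZXZV$, and $\frac12(P+Q)^2\le P^2+Q^2$ for symmetric
$P,Q$. Hence \eqref{eq:e1}--\eqref{eq:e3} show that \eqref{eq:hyp} holds with
\[
K(s)=\sqrt s\,(I+V^2)+4sV^2.
\]
As $K(1)=I+5V^2$, the proposition follows from Lemma~\ref{lem:interp}.
\end{proof}

\subsection{The lower bound}

Write the maximum over $i$ in \eqref{eq:Lambda} as a maximum over probability
vectors $w$. The resulting expression is convex in $z$ and linear in $w$,
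which ranges over a compact convex set. The minimax theorem therefore gives
the dual formula (cf.\ \cite[Lemma 3.2]{BBvH23})
\begin{equation}\label{eq:dual}
\Lambda=\max_w\inf_z\sum_i\Big(\frac{w_i}{z_i}+q_iz_i\Big)
=\max_w\,2\sum_i\sqrt{w_iq_i},\qquad q_i:=\sum_jb_{ij}^2w_j.
\end{equation}
The role of $z$ will be played by the diagonal of the resolvent of $X$,
evaluated just above the median of the top eigenvalue.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Assume $\sigma_*=1$, and let $w$ attain the maximum in \eqref{eq:dual}. Then
$w_i,q_i\le1$. Write $\lambda_1=\lambda_{\max}(X)$, let $u$ be a measurably
chosen unit eigenvector for $\lambda_1$, and let $m$ be a median of
$\lambda_1$. As a function of $(g_{ij})_{i\ge j}$, the eigenvalue $\lambda_1$
is convex and $\sqrt2$-Lipschitz. It is thus differentiable almost everywhere,
with
\[
\frac{\partial\lambda_1}{\partial g_{ij}}=(2-\delta_{ij})b_{ij}u_iu_j.
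\]
The Gaussian Poincar\'e inequality \cite[Theorem 3.20]{BLM13} gives
$\operatorname{Var}\lambda_1\le2$, so $m\le\EE\lambda_1+\sqrt2$.

Define $h(x)=1$ for $x\le m$, $h(x)=\cos^2((x-m)/2)$ for $m\le x\le m+\pi$,
and $h(x)=0$ for $x\ge m+\pi$. Then $h$ is $C^1$ and
$|h'(x)|\le\sqrt{h(x)}\,\mathbf 1_{x>m}$. We abbreviate $h=h(\lambda_1)$ and
$h'=h'(\lambda_1)$. Put $\lambda=m+\pi+1$ and $G=(\lambda I-X)^{-1}$. All
integrands below that involve $G$ vanish outside the event
$\{\lambda_1\le m+\pi\}$. On this event $0<G\le I$, so that
\begin{equation}\label{eq:ward}
\sum_jG_{ij}^2\le G_{ii}.
\end{equation}

The identity $(\lambda I-X)G=I$ and a direct differentiation give
\[
\frac1{G_{ii}}=\lambda-\sum_jb_{ij}g_{ij}\frac{G_{ij}}{G_{ii}},\qquad
\frac{\partial}{\partial g_{ij}}\frac{G_{ij}}{G_{ii}}
=b_{ij}\Big(G_{jj}-\frac{G_{ij}^2}{G_{ii}}\Big);
\]
for $j=i$ both sides of the second formula vanish. Multiply the first formula
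by $h$ and integrate by parts in $g_{ij}$. This is allowed because
$hG_{ij}/G_{ii}$ is locally Lipschitz and, as $1/G_{ii}\le\lambda-X_{ii}$,
grows at most polynomially together with its gradient. We obtain
\begin{align*}
\EE\Big[h\Big(\frac1{G_{ii}}+\sum_jb_{ij}^2G_{jj}\Big)\Big]
&=\lambda\,\EE h+\EE\Big[h\sum_jb_{ij}^2\frac{G_{ij}^2}{G_{ii}}\Big]
-\EE\Big[h'u_i\sum_j(2-\delta_{ij})b_{ij}^2u_j\frac{G_{ij}}{G_{ii}}\Big]\\
&\le(\lambda+1)\,\EE h+2\,\EE\frac{|h'u_i|}{\sqrt{G_{ii}}},
\end{align*}
by \eqref{eq:ward} and the Cauchy--Schwarz inequality. Now multiply by $w_i$,
use
\[
\frac{2w_i|h'u_i|}{\sqrt{G_{ii}}}\le\frac{hw_i^2}{G_{ii}}
+u_i^2\mathbf 1_{\lambda_1>m},
\]
and sum over $i$. Since $\PP[\lambda_1>m]\le\frac12\le\EE h$, the result is
\[
\EE\Big[h\sum_i\Big(\frac{w_i(1-w_i)}{G_{ii}}+q_iG_{ii}\Big)\Big]
\le(\lambda+2)\,\EE h.
\]
The $i$th summand is at least $2\sqrt{w_iq_i(1-w_i)}\ge2\sqrt{w_iq_i}-2w_i$,
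so the sum is at least $\Lambda-2$. Therefore
\[
\Lambda\le\lambda+4\le\EE\lambda_1+\sqrt2+\pi+5\le\EE\|X\|+10.\qedhere
\]
\end{proof}

\section{Extensions and complements}\label{sec:ext}

\subsection{Dependent entries}

In this subsection $X=A_0+W$ with $W=\sum_{k\ge1}g_kA_k$, where the $A_k$ are
Hermitian. We write $\cS(Z)=\EE[WZW]=\sum_{k\ge1}A_kZA_k$ and $v=v(X)$. By
definition, $v$ is the norm of the map $c\mapsto\sum_{k\ge1}c_kA_k$ from
$\ell_2$ to the Hilbert--Schmidt space. It is also the norm of the adjoint, so
\begin{equation}\label{eq:v}
\Big\|\sum_{k\ge1}c_kA_k\Big\|_\HS^2\le v^2\sum_{k\ge1}|c_k|^2,\qquad
\EE|\Tr[WY]|^2\le v^2\|Y\|_\HS^2
\end{equation}
for all complex numbers $c_k$ and all complex matrices $Y$. The following
lemma replaces the computation that led to \eqref{eq:e2}. It is a variant of
the estimates in \cite{BBvH23,BKNPW26} that control crossing terms by $v$.

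\begin{lem}\label{lem:cross}
For every $Z>0$ we have $\EE[\cS(ZWZ)^2]\le v^4\|Z\|^2\,\cS(Z^2)$.
\end{lem}

\begin{proof}
Fix a vector $u$. Put $y_k=ZA_ku$ and $Y_a=\sum_{k\ge1}y_ke_a^*A_k$, where
$(e_a)$ is the standard basis. The $a$th coordinate of $\cS(ZWZ)u$ is
$\sum_ke_a^*A_kZWy_k=\Tr[WY_aZ]$. The second inequality in \eqref{eq:v} thus
gives
\[
\EE|\cS(ZWZ)u|^2\le v^2\|Z\|^2\sum_a\|Y_a\|_\HS^2.
\]
The $(b,c)$ entry of $Y_a$ is $\sum_k(y_k)_b(A_k)_{ac}$. By the first
inequality in \eqref{eq:v},
\[
\sum_a\|Y_a\|_\HS^2=\sum_b\Big\|\sum_k(y_k)_bA_k\Big\|_\HS^2
\le v^2\sum_k|y_k|^2=v^2\langle u,\cS(Z^2)u\rangle.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We apply Lemma~\ref{lem:interp} with $V=vI$. For an $s$-stationary pair,
Lemma~\ref{lem:stat} reads
\[
sv^2Z\rho Z\le\rho,\qquad sv^2\|Z\|^2\le1,\qquad
s\Tr[\rho\,\cS(Z^2)]\le\Tr\rho.
\]
The first term in \eqref{eq:hyp} equals $-v^2\Tr[\rho Z]\le0$. For the second
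term, Lemma~\ref{lem:cross} and these three inequalities give
\begin{align*}
s^2\,\EE\Tr[\rho\,\cS(ZWZ)^2]&\le s^2v^4\|Z\|^2\Tr[\rho\,\cS(Z^2)]\le v^2\Tr\rho,\\
s^2\,\EE\Tr[\rho(v^2ZWZ)^2]&=s^2v^4\Tr[Z\rho Z\,\cS(Z^2)]\le v^2\Tr\rho.
\end{align*}
Hence \eqref{eq:hyp} holds with $K(s)=2sv^2I$, and we conclude that
\[
\EE\Tr e^X\le e^{2v+2v^2}\inf_{Z>0}\Tr\exp\big(A_0+Z^{-1}+\cS(Z)\big).
\]
Apply this to $\pm\beta X$ with $\beta>0$, replacing $Z$ by $Z/\beta$. By
\eqref{eq:lehner},
\[
\EE e^{\beta\|X\|}\le2n\exp\big(\beta\|\Xf\|+2\beta v+2\beta^2v^2\big).
\]
Jensen's inequality gives $\EE\|X\|\le\|\Xf\|+2v+2\beta v^2+\beta^{-1}\log2n$,
and it remains to optimize over $\beta$. For $n\ge2$ we have
$2(1+\sqrt{2\log2n})\le6.5\sqrt{\log n}$, which yields the second assertion
and also \eqref{eq:ten}.
\end{proof}

\subsection{Nonsymmetric matrices}

Let $X$ be an $n\times m$ matrix with independent entries
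$X_{ij}\sim N(0,b_{ij}^2)$, and define
\[
\Lambda_{\rm rect}:=\inf_{x,y>0}\max\bigg\{
\max_i\Big(\frac1{x_i}+\sum_jb_{ij}^2y_j\Big),\
\max_j\Big(\frac1{y_j}+\sum_ib_{ij}^2x_i\Big)\bigg\}.
\]

\begin{cor}
For a universal constant $C$,
\[
\Lambda_{\rm rect}-10\max_{ij}|b_{ij}|\le\EE\|X\|
\le\Lambda_{\rm rect}+C\,\EE\max_{ij}|X_{ij}|.
\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to
$\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$, which has the
same norm as $X$.
\end{proof}

No constant is lost in this reduction. If $\sigma_1^2=\max_i\sum_jb_{ij}^2$
and $\sigma_2^2=\max_j\sum_ib_{ij}^2$, then $x_i=1/\sigma_2$ and
$y_j=1/\sigma_1$ give $\Lambda_{\rm rect}\le\sigma_1+\sigma_2$, the leading
term of \cite[Theorem 3.1]{BvH16}. Unlike the error in that theorem, however,
ours can grow with the larger of the two dimensions.

\subsection{Non-Gaussian variables}

The upper bound carries over to other symmetric distributions by comparing
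moments, as in \cite[Corollary 3.2]{BvH16}. For bounded entries the leading
term still depends only on the variances.

\begin{cor}
Let $X$ be a symmetric matrix whose entries $\{X_{ij}:i\ge j\}$ are
independent and symmetrically distributed.
\begin{enumerate}
\item[(i)] If $\EE X_{ij}^{2p}\le\EE(b_{ij}g_{ij})^{2p}$ for all $i,j$ and
$p\in\mathbb N$, then $\EE\|X\|\le\Lambda+13\Gamma$.
\item[(ii)] If $\EE X_{ij}^2=b_{ij}^2$ and $|X_{ij}|\le c_{ij}=c_{ji}$, then
$\EE\|X\|\le\Lambda+14\Gamma_c$, where $\Gamma_c$ is defined like $\Gamma$
with $c_{ij}$ in place of $b_{ij}$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Choose $r$ so that the diagonal matrix $rI-\lambda L$ is nonnegative, and
expand $e^{-r}\Tr\exp(rI-\lambda L+L^{1/2}XL^{1/2})$. This shows that the trace
in \eqref{eq:mgf} is a power series in the entries of $X$ with nonnegative
coefficients. The expectation of each monomial lies between zero and its
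Gaussian value. Thus \eqref{eq:mgf} remains valid under \eqref{eq:norm}, and
the rest of the proof is unchanged.

(ii) We may assume that $\Gamma_c=1$ and $c_{ij}^2\le1/L_j$ for all $i,j$.
Conditionally on their absolute values, the entries of $X$ have independent
random signs. By the proof of (i), inequality \eqref{eq:mgf} holds
conditionally, with $X_{ij}^2$ in place of $b_{ij}^2$. We use it with
$z_j'=z_j/(1+z_j)$ in place of $z_j$. Since $L_iX_{ij}^2\in[0,1]$ and
$e^{z_j'}\le1/(1-z_j')=1+z_j$, convexity gives
\[
\EE\exp(L_iX_{ij}^2z_j')\le1+L_ib_{ij}^2(e^{z_j'}-1)\le\exp(L_ib_{ij}^2z_j).
\]
The entries of a row are independent, and $1/z_i'=1/z_i+1$. Taking
expectations therefore yields \eqref{eq:mgf} with $10$ in place of $9$, and we
conclude as before.
\end{proof}

\subsection{Tail bounds}

Since Theorem~\ref{thm:main} is two-sided, it gives concentration around the
explicit number $\Lambda$.

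\begin{cor}
In the setting of Theorem~\ref{thm:main}, for all $t\ge0$,
\[
\PP\big[\|X\|\ge\Lambda+13\Gamma+t\big]\le e^{-t^2/4\sigma_*^2},\qquad
\PP\big[\|X\|\le\Lambda-10\sigma_*-t\big]\le e^{-t^2/4\sigma_*^2}.
\]
\end{cor}

\begin{proof}
The norm is a $\sqrt2\sigma_*$-Lipschitz function of $(g_{ij})_{i\ge j}$. By
Gaussian concentration \cite[Theorem 5.6]{BLM13}, it deviates from its mean by
$t$ in a given direction with probability at most $e^{-t^2/4\sigma_*^2}$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Sparse random matrices}\label{sec:sparse}

Let $(b_{ij})$ be the adjacency matrix of any graph on $n\ge2$ vertices, with
maximal degree $k\ge1$. Theorem~\ref{thm:main} and \eqref{eq:ten} give
\[
\Lambda-10\le\EE\|X\|\le\Lambda+10\sqrt{\log n}.
\]
By comparison, \eqref{eq:fock} has the extra term $k^{1/6}(\log n)^{1/3}$,
which dominates as soon as $k\gg\log n$.

The number $\Lambda$ is often easy to compute. For a $k$-regular graph, the
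uniform vector $w$ in \eqref{eq:dual} shows that $\Lambda=2\sqrt k$. Hence
$\EE\|X\|\ge2\sqrt k-10$, whatever the size and geometry of the graph. For a
bipartite graph with degrees $k_1$ on one side and $k_2$ on the other,
$\Lambda=\sqrt{k_1}+\sqrt{k_2}$. Here the upper bound is
$\Lambda_{\rm rect}\le\sigma_1+\sigma_2$, and the lower bound follows from
\eqref{eq:dual} by spreading mass $\frac12$ uniformly over each side.

\subsection{Stars}\label{sec:stars}

We finally show that both errors in Theorem~\ref{thm:main} have the right
order. Let the graph consist of $m$ disjoint stars with $d\ge2$ leaves each.
By Section~\ref{sec:sparse},
\[
\Lambda=\sqrt d+1,\qquad\sigma=\sqrt d,\qquad\sigma_*=1,\qquad
\Gamma=\sqrt{\log(m(d+1)+1)}.
\]
The norm $\|X\|$ is the maximum of $m$ independent copies of the length $R$ of
a standard Gaussian vector in $\mathbb R^d$.

For $m=1$ we have $\EE\|X\|\le\sqrt d=\Lambda-\sigma_*$. So the term
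$\sigma_*$ in the lower bound is needed, however large $\sigma$ is.

Now let $m\ge\max(d,3)$. The density $f(r)\propto r^{d-1}e^{-r^2/2}$ of $R$ is
maximal at $r_0=\sqrt{d-1}$. As $\operatorname{Var}R\le1$, Chebyshev's
inequality gives $f(r_0)\ge3/16$. Since $(\log f)''\ge-2$ on $[r_0,\infty)$,
we have $f(r_0+t)\ge\frac3{16}e^{-t^2}$ for $t\ge0$, and so
\[
\PP\big[R\ge r_0+\sqrt{\log m}-1\big]\ge\frac3{16m}.
\]
Thus $\|X\|$ exceeds this level with probability at least $1-e^{-3/16}$.
Together with $\operatorname{Var}\|X\|\le2$ and $\Gamma\le2\sqrt{\log m}$, this
yields
\[
\EE\|X\|\ge\Lambda+\tfrac12\Gamma-C
\]
for a universal constant $C$. As $m\to\infty$, we can choose $d\le m$ so that
$\sigma/\Gamma$ tends to zero, to infinity, or stays of order one. The term
$\Gamma$ in the upper bound is therefore of the correct order in each of these
regimes.

\end{document}
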